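\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ls}{(-\Delta)^{s}}
\newcommand{\PV}{\mathrm{PV}\!\!}
\newcommand{\uu}{\underline{u}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Per}{Per}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{The Simons cone and De Giorgi's conjecture\\ for the fractional Allen--Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is $s_0<1/2$ such that, for every $s\in(s_0,1)$, the equation $\Ls u+W'(u)=0$ has a global minimizer in $\R^8$ and a bounded monotone solution in $\R^9$ which are not one-dimensional. This range includes the half-Laplacian. It also includes part of the regime $s<1/2$, where we deduce that the Simons cone minimizes the fractional perimeter. The proof is a Lyapunov--Schmidt reduction carried out with inequalities. It rests on an expansion of the kernel in Fermi coordinates, in which an exact odd solution takes the place of the one-dimensional profile.
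\end{abstract}

\tableofcontents

\section{Introduction}

The fractional Allen--Cahn equation
\begin{equation}\label{eq}
F(u):=\Ls u+W'(u)=0\quad\text{in }\R^n,\qquad 0<s<1,
\end{equation}
describes the equilibria of a two-phase medium with long range interactions. For $s=1/2$ it is also the Peierls--Nabarro model of a crystal dislocation, and the boundary reaction problem for harmonic functions in a half-space. Here
\[
\Ls u(x)=c_n\,\PV\int_{\R^n}\frac{u(x)-u(\tilde x)}{|x-\tilde x|^{n+2s}}\,d\tilde x,
\]
where $c_n=c_{n,s}$ is chosen so that the symbol is $|\xi|^{2s}$. We assume that
\begin{equation}\label{W}
W\in C^\infty(\R)\text{ is even},\qquad W\ge0,\qquad W(\pm1)=0,\qquad W'''>0\text{ in }(0,1).
\end{equation}
Then $W'<0$ in $(0,1)$ and $W''(\pm1)>0$. The main examples are $(1-u^2)^2/4$ and $(1+\cos\pi u)/\pi^2$.

Equation \eqref{eq} is the Euler equation of the energy
\[
\mathcal E(u;\Omega)=\frac{c_n}4\iint_{Q(\Omega)}\frac{|u(x)-u(\tilde x)|^2}{|x-\tilde x|^{n+2s}}+\int_\Omega W(u),\qquad Q(\Omega)=\R^{2n}\setminus(\Omega^c\times\Omega^c).
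\]
A solution with $|u|\le1$ is a \emph{minimizer} if no compactly supported perturbation lowers its energy. In view of the equation, this means that
\begin{equation}\label{min}
\frac12\int\psi\,\Ls\psi+\int\big(W(u+\psi)-W(u)-W'(u)\psi\big)\ge0\qquad\text{for all }\psi\in C_c^\infty(\R^n).
\end{equation}
Savin and Valdinoci \cite{SV} showed that, at large scales, the energy $\Gamma$-converges to the perimeter if $s\ge1/2$. If $s<1/2$, the limit is the fractional perimeter of Caffarelli, Roquejoffre and Savin \cite{CRS},
\[
\Per_{2s}(E;\Omega)=\iint_{Q(\Omega)}\frac{1_E(x)1_{E^c}(\tilde x)}{|x-\tilde x|^{n+2s}} .
\]

For the classical Laplacian, the link with minimal surfaces led De Giorgi to conjecture that a bounded solution with $\partial_nu>0$ is \emph{one-dimensional}, that is, of the form $f(e\cdot x)$, at least for $n\le8$. This was proved for $n=2,3$ in \cite{GG,AC}, and for $n\le8$ in \cite{S} under the assumption that $u\to\pm1$ as $x_n\to\pm\infty$. The case $n=4$ follows from \cite{CFFFS,LLW}, and the preprint \cite{O} treats all $n\le8$. In the opposite direction, del Pino, Kowalczyk and Wei \cite{dPKW} found a counterexample in $\R^9$ by a Lyapunov--Schmidt reduction. In $\R^8$ there are stable solutions \cite{PW} and minimizers \cite{LWW} which are asymptotic to the \emph{Simons cone}
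\[
\Sigma=\{(x',x'')\in\R^4\times\R^4:|x'|=|x''|\}.
\]

For equation \eqref{eq} the conjecture is known for $n=2$ \cite{CSM,CS,SiV}, for $n=3$ \cite{CC,DFV}, and for $n=4$, $s=1/2$ \cite{FiS}. In higher dimensions one has the following result. It is due to Savin for $s\ge1/2$, and to Dipierro, Serra and Valdinoci for $s<1/2$.

\begin{theorem}[\cite{S1,S2,DSV}]\label{thknown}
Let $W(u)=(1-u^2)^2/4$. There is $s_1<1/2$ such that the following holds for $s\in(s_1,1)$. Minimizers are one-dimensional if $n\le7$. Solutions with $\partial_nu>0$ and $u\to\pm1$ as $x_n\to\pm\infty$ are one-dimensional if $n\le8$.
\end{theorem}

Much less is known about counterexamples. Chan, Liu and Wei \cite{CLW} developed a gluing method for $s\in(1/2,1)$, applied it to the catenoid, and announced counterexamples in that range. We have not seen a published proof of the latter, and we know of no counterexample, in any dimension, for $s\le1/2$. The natural candidate for a minimizer has been the saddle-shaped solution, which is odd with respect to the cone. It was constructed by Cinti \cite{Ci1,Ci2}. Felipe-Navarro and Sanz-Perela \cite{FS1} proved that it is unique, and that it is stable in even dimensions $n\ge14$. Their results do not give minimality.

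We show that counterexamples appear in the same dimensions as for the Laplacian. Let $U$ be the saddle-shaped solution in $\R^8$ (see Proposition \ref{known}).

\begin{theorem}\label{main}
Let $W$ satisfy \eqref{W}. There is $s_0=s_0(W)\in(0,1/2)$ such that the following holds for every $s\in(s_0,1)$.
\begin{itemize}
\item[(i)] For every $n\ge8$ there is a minimizer in $\R^n$ which is not one-dimensional. For $n=8$ it can be chosen with $|u-U|\le C(1+|x|)^{-5/2}$.
\item[(ii)] For every $n\ge9$ there is a solution to \eqref{eq} with $|u|<1$ and $\partial_nu>0$ which is not one-dimensional.
\end{itemize}
\end{theorem}

In particular, the bound $n\le7$ in Theorem \ref{thknown} is optimal for all $s>\max\{s_0,s_1\}$. The case $s<1/2$ has a geometric consequence.

\begin{corollary}\label{cor}
There is $\sigma_0<1$ such that, for $\sigma\in(\sigma_0,1)$, the set $\{|x'|>|x''|\}\subset\R^8$ minimizes $\Per_\sigma$ in every ball.
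\end{corollary}

For $\sigma$ close to $1$, minimizing cones are flat up to dimension $7$ \cite{CV}, so this dimension is optimal too. The stability of nonlocal Lawson cones was studied in \cite{DPW,FS1}.

Our starting point is the scheme by which Rizzi \cite{R}, following Pacard and Ritor\'e \cite{PR}, attaches a transition layer to the Clifford torus. One perturbs a symmetric hypersurface, expands the operator in Fermi coordinates, and reads off a geometric operator from the error inside the layer. The rest of the error is absorbed by means of $W''(\pm1)>0$. We apply this scheme to $\Sigma$, which is the cone over the Clifford hypersurface $S^3\times S^3$, and we use it to produce subsolutions. The new ingredient is that the function we write in Fermi coordinates is the exact solution $U$. Section \ref{idea} explains why this matters.

We also use several earlier ideas. Barriers made of a profile and a small additive correction appear, for nonlocal equations, in \cite{IS}. Minimizers are trapped near the cone in \cite{LWW}. The passage from dimension $8$ to dimension $9$ is modelled on Jerison and Monneau \cite{JM}, and the sliding method is due to Berestycki and Nirenberg \cite{BN}.

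\begin{remark}
We do not prove that the solution in Theorem \ref{main}(ii) tends to $\pm1$ as $x_n\to\pm\infty$. It is thus a counterexample to De Giorgi's statement in its original form, and we make no claim about the variant with limits. The method gives no information for $s\le s_0$.
\end{remark}

\section{Geometric preliminaries}

From now on $s\in[1/3,1)$. The positive constants $C,c$, and those in $O(\cdot)$, depend only on $W$ when $s\le1/2$. They may also depend on $s$ when $s>1/2$. Constants $C_s$ may always depend on $s$.

All our kernels are even in the increment $w$ up to a relative error $O(|w|)$, and in this section and Section \ref{approx} they act on $C^2$ functions. Hence a principal value is the same whether we remove small balls, remove their images under a diffeomorphism, or replace $|w|^2$ by $|w|^2+\epsilon^2$. We use this without further comment.

\subsection{The reduced kernel}

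For $x=(x',x'')\in\R^4\times\R^4$ we set $x^*=(x'',x')$ and
\[
a=|x'|,\qquad b=|x''|,\qquad y=\frac{a+b}{\sqrt2},\qquad z=\frac{a-b}{\sqrt2},\qquad \varpi=\frac32\log(ab).
\]
Thus $z$ is the signed distance from $\Sigma$. We write $\Sigma^\pm=\{\pm z>0\}$. A function is \emph{invariant} if it depends only on $(a,b)$. We then regard it also as a function of $p=(y,z)$.

\begin{lemma}\label{kernel}
Let $u$ be bounded, invariant and of class $C^2$. At points with $ab>0$ we have $\Ls u(p)=\PV\int(u(p)-u(q))k(p,q)\,dq$, where $q$ has radii $(\tilde a,\tilde b)$ and
\[
k(p,q)=\frac{c_2\,e^{\varpi(q)-\varpi(p)}}{|p-q|^{2+2s}}\;G\Big(\frac{|p-q|^2}{a\tilde a},\frac{|p-q|^2}{b\tilde b}\Big).
\]
The function $G$ is positive and Lipschitz on $[0,1]^2$, and $G(0,0)=1$.
\end{lemma}

\begin{proof}
Fix $e\in S^3$. Integration over the orbit of $q$ gives
\[
k(p,q)=c_8(\tilde a\tilde b)^3\iint_{S^3\times S^3}\big(|p-q|^2+a\tilde a|\theta_1-e|^2+b\tilde b|\theta_2-e|^2\big)^{-4-s}d\theta_1d\theta_2 .
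\]
In terms of $t=|\theta-e|$, the measure on $S^3$ is $4\pi t^2(1-t^2/4)^{1/2}dt$. Rescaling the two chords, we find the stated formula with
\[
G(\xi_1,\xi_2)=\frac{16\pi^2c_8}{c_2}\int_0^\infty\!\!\int_0^\infty\frac{X^2Y^2(1-\xi_1X^2/4)_+^{1/2}(1-\xi_2Y^2/4)_+^{1/2}}{(1+X^2+Y^2)^{4+s}}\,dX\,dY .
\]
Since $c_8\int_{\R^6}(1+|\xi|^2)^{-4-s}d\xi=c_2$, we have $G(0,0)=1$. Moreover, for $\xi_1\le1$,
\[
|\partial_{\xi_1}G|\le C\int_0^{2/\sqrt{\xi_1}}X^4(1+X)^{-5-2s}(1-\xi_1X^2/4)^{-1/2}dX\le C,
\]
and the same holds for $\xi_2$.
\end{proof}

\subsection{The kernel in Fermi coordinates}

If a hypersurface with unit normal $\nu$ is, to second order, the graph of $\frac12A(w',w')$ in the direction $\nu$, its mean curvature is $H=\tr A=-\operatorname{div}\nu$.

Let $N\in\{2,8\}$ and write $w=(w',w_N)\in\R^N$. Fix $\mu,\rho>0$ and $z\in\R$ with $\mu\rho\le C$ and $|z|\le\rho$. We say that a function $\Theta$ on $B_\rho\subset\R^N$ is \emph{admissible with curvature $H$} if
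\begin{equation}\label{adm}
|\Theta(w)-\Lambda(w)|\le\frac{C\mu}{\rho}(|z|+|w|)^2,\qquad|\Theta(w)-\Theta(-w)|\le C\mu|w|,
\end{equation}
where
\[
\Lambda(w)=\frac{N+2s}2\,(2z+w_N)\frac{A(w',w')}{|w|^2}-(z+w_N)\tr A+g\cdot w
\]
for some symmetric matrix $A$ and some $g\in\R^N$ with
\[
|A|+|g|\le C\mu,\qquad H=\tr A-2g_N .
\]
In particular, $|\Theta(w)|\le C\mu(|z|+|w|)$.

\begin{lemma}\label{fermi}
Let $\gamma(w')$, $|w'|\le\rho$, parametrize a hypersurface of $\R^N$ with unit normal $\nu(w')$. Suppose that $D\gamma(0)$ is an isometry, that $D^2\gamma(0)=A\,\nu(0)$, and that $|D^2\gamma|+\rho|D^3\gamma|\le C\mu$. Suppose also that
\[
\Phi(w)=\gamma(w')+(z+w_N)\nu(w')
\]
is $C$-bi-Lipschitz on $B_\rho$, with Jacobian $J\Phi$. Then
\[
\Theta_0(w)=\Big(\frac{|w|}{|\Phi(w)-\Phi(0)|}\Big)^{N+2s}J\Phi(w)-1
\]
is admissible, with this $A$ and with $g=0$.
\end{lemma}

\begin{proof}
Put $\varrho=|z|+|w|$. In the frame given by $D\gamma(0)$ and $\nu(0)$,
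\[
\gamma(w')-\gamma(0)=\big(w',\tfrac12A(w',w')\big)+O(\mu|w'|^3/\rho),\qquad\nu(w')=(-Aw',1)+O(\mu|w'|^2/\rho),
\]
and these expansions can be differentiated once. Since $\mu^2\le C\mu/\rho$, it follows that
\begin{align*}
|\Phi(w)-\Phi(0)|^2&=|w|^2-(2z+w_N)A(w',w')+O(\mu|w|^2\varrho^2/\rho),\\
J\Phi(w)&=1-(z+w_N)\tr A+O(\mu\varrho^2/\rho).
\end{align*}
This gives the first estimate in \eqref{adm}. For the second, note that $|D^2\Phi|\le C\mu$. So, up to errors $O(\mu|w|)$, we can replace $J\Phi(w)$ by $J\Phi(0)$ and $|\Phi(w)-\Phi(0)|/|w|$ by $|D\Phi(0)w|/|w|$. Both of these are even in $w$.
\end{proof}

\subsection{Two hypersurfaces with negative mean curvature}

We need one hypersurface for the region near the vertex of $\Sigma$, and one for the region near infinity. The first is a level set of the function
\[
\varphi=(a^2-b^2)|x|=2yz|x|
\]
of Bombieri, De Giorgi and Giusti \cite{BDG}. The second is the image of $\Sigma$ under a diffeomorphism.

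\begin{lemma}\label{geom}
There are a diffeomorphism $\Psi$ of $\R^8$ commuting with $O(4)\times O(4)$, and numbers $\varphi_0>0$ and $K\ge2$, all independent of $s$ and $W$, with the following properties.
\begin{itemize}
\item[(a)] $|D^j(\Psi-\mathrm{id})|\le C(1+|x|)^{-5/2-j}$ for $j\le4$, and $\|\Psi-\mathrm{id}\|_{C^1}\le1/10$. The map $\Psi$ does not decrease $a$ and does not increase $b$.
\item[(b)] In $\{y\ge2,\ |z|\le y/10\}$ we have $\Psi(y,z)=\Gamma(y)+z\nu(y)$. Here $\Gamma$ is a plane curve parametrized by arc length, with normal $\nu$ and curvature $\kappa$, and
\[
|\kappa|+y|\kappa'|\le Cy^{-9/2},\qquad H_\Gamma:=\kappa-2\,\nu\cdot\nabla\varpi(\Gamma)\le-c\,y^{-9/2}.
\]
\item[(c)] The hypersurface $S=\{\varphi=\varphi_0\}$, oriented by $\nabla\varphi$, has $H<0$.
\item[(d)] $\{\varphi\ge\varphi_0\}\cap\{|x|\ge4K\}\subset\Psi(\Sigma^+)$ and $\Psi(\overline{\Sigma^+})\cap\{4\le|x|\le5\}\subset\{\varphi>\varphi_0\}$.
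\end{itemize}
\end{lemma}

\begin{proof}
Let $h(y)=\tau y^{-5/2}$ for $y\ge1$, where $\tau>0$ is small. Define $\vartheta$ by $\sin\vartheta=h'$, and set, in the $(y,z)$-plane,
\[
\Gamma(y)=\Big(y+\int_y^\infty(1-\cos\vartheta),\ h(y)\Big),\qquad\nu=(-\sin\vartheta,\cos\vartheta).
\]
Then $\Gamma'=(\cos\vartheta,\sin\vartheta)$ and $\kappa=h''/\cos\vartheta$. Since $2\varpi=3\log(y^2-z^2)+\mathrm{const}$,
\[
H_\Gamma=h''+\frac{6h'}y+\frac{6h}{y^2}+O(\tau^2y^{-9/2})=\tau y^{-9/2}\Big(-\frac14+O(\tau)\Big).
\]
For $|z|\le y/5$, the displacement $Y=(Y_1,Y_2)=\Gamma(y)+z\nu(y)-(y,z)$ satisfies
\[
Y_2=h(1+O(\tau)),\qquad|Y_1|\le h\big(\tfrac12+O(\tau)\big).
\]
Hence $|Y_1|\le Y_2$, which means that $Y$ increases $a$ and decreases $b$. We set $\Psi=\mathrm{id}+\chi_1(y)\chi_2(z/y)Y$, where $\chi_1,\chi_2$ are smooth cutoff functions with values in $[0,1]$. We take $\chi_1=0$ for $y\le1$, $\chi_1=1$ for $y\ge2$, $\chi_2=1$ on $[-\frac1{10},\frac1{10}]$, and $\chi_2$ supported in $(-\frac15,\frac15)$. The displacement vanishes near $\{ab=0\}$, so $\Psi$ extends equivariantly to $\R^8$. Fixing $\tau$ small, we get (a) and (b).

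For (c), write $a=r\cos\theta$ and $b=r\sin\theta$. Then $\varphi=r^3\cos2\theta$ and $|\nabla\varphi|=r^2E$, where $E^2=9-5\sin^22\theta$. The volume element is a multiple of $r^7\sin^32\theta\,dr\,d\theta$. Therefore
\[
\operatorname{div}\frac{\nabla\varphi}{|\nabla\varphi|}=\frac1r\Big(\frac{21\cos2\theta}E-\frac1{\sin^32\theta}\,\partial_\theta\frac{2\sin^42\theta}E\Big)=\frac{45\cos^32\theta}{rE^3},
\]
which is positive in $\Sigma^+$.

The map $\Psi$ does not decrease $z$, and it increases $z$ strictly on $\Sigma\cap\{y\ge2\}$. So the compact set $\Psi(\overline{\Sigma^+})\cap\{4\le|x|\le5\}$ lies in $\Sigma^+$. We let $\varphi_0$ be half the minimum of $\varphi$ on it. By (a), on $\Sigma^+\setminus\Psi(\Sigma^+)$ we have $z\le C|x|^{-5/2}$, hence $\varphi\le C|x|^{-1/2}$. This gives the first inclusion in (d) when $K$ is large.
\end{proof}

Let $d$ be the signed distance from $S$, positive in $\{\varphi>\varphi_0\}$. Outside a ball, $S$ is a graph over $\Sigma$ with decaying derivatives. So there is $\rho_1>0$ such that $d$ is smooth, with bounded derivatives, in $\{|d|<4\rho_1\}$. Taking $\rho_1$ smaller, we may assume that the Fermi charts built on graph coordinates of radius $\rho_1$ are uniformly bi-Lipschitz up to distance $2\rho_1$. We put $\tilde d=T(d)$, where $T$ is smooth, odd and nondecreasing, is the identity on $[0,2\rho_1]$, and is constant on $[3\rho_1,\infty)$.

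\section{Functional setting}

\subsection{Regularity and the maximum principle}

The resolvent $(1+\Ls)^{-1}$ has a positive kernel, and it gains any number less than $2s$ of derivatives in the H\"older scale. Writing $u=(1+\Ls)^{-1}(u-W'(u))$, we see that every entire solution with $|u|\le1$ is smooth, with $\|u\|_{C^3}\le C$.

We use two standard forms of the maximum principle. In both, $\psi$ is bounded and continuous, and it is of class $C^\beta$, for some $\beta>2s$, near the points where the operator is evaluated.
\begin{itemize}
\item[(M1)] If $\psi\ge0$, $\psi(x_0)=0$ and $\Ls\psi(x_0)\ge0$, then $\psi\equiv0$.
\item[(M2)] If $\Ls\psi+V\psi\ge0$ and $V\ge V_0$ in $\{\psi<0\}$, for a constant $V_0>0$, then $\psi\ge0$.
\end{itemize}
The first is clear from the definition of $\Ls$. For the second, suppose that $\inf\psi=-m<0$. Subtract from $\psi$ a very wide bump of height $m/2$, centred at a point where $\psi<-3m/4$, and evaluate at a minimum point of the difference.

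We fix $\alpha_0,\delta_0>0$ such that $W''\ge\alpha_0$ on the two intervals
\[
I_-=[-1,-1+\delta_0],\qquad I_+=[1-\delta_0,1],
\]
and we set $\alpha_1=\max_{[-1,1]}|W''|$.

\subsection{The layer and the saddle}

We rely on the following known results, which hold for all $s\in(0,1)$ under assumption \eqref{W}.

\begin{proposition}\label{known}
{\rm(i) \cite{CS}} Equation \eqref{eq} in $\R$ has a unique increasing solution $v$ with $v(0)=0$ and $v(\pm\infty)=\pm1$. It is odd, and $v'>0$.

{\rm(ii) \cite{Ci1,Ci2,FS1,FS2}} Equation \eqref{eq} in $\R^8$ has an invariant solution $U$ with $|U|<1$, $U(x^*)=-U(x)$ and $U>0$ in $\Sigma^+$. It is nondecreasing in $a$ and nonincreasing in $b$, and
\begin{equation}\label{asym}
\sup_{|x|\ge R}|U(x)-v(z)|\to0\qquad\text{as }R\to\infty .
\end{equation}
\end{proposition}

By \eqref{asym}, we can fix $D=D(s)\ge1$ such that $|U|\ge1-\delta_0/2$ and $|v(z)|\ge1-\delta_0/2$ wherever $|z|\ge D$.

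\begin{lemma}\label{tails}
Let $u$ be either $U$ or $v(z)$. At points with $|z|\ge4D$,
\[
|u-\sgn z|+|\nabla u|+|D^2u|\le C|z|^{-2s}.
\]
\end{lemma}

\begin{proof}
We treat $U$. The argument for $v$ is the same, in one variable. Suppose that $|\psi|\le C$ everywhere, and that $|\Ls\psi+V\psi|\le Ct^{-2s}$ in $B_{t/2}(x_0)$, with $V\ge\alpha_0$ there. Let $\zeta_0\in C_c^\infty(B_{1/2})$ satisfy $0\le\zeta_0\le1=\zeta_0(0)$. By (M2), for a suitable $C'$,
\[
|\psi(x)|\le C\big(1-\zeta_0((x-x_0)/t)\big)+C't^{-2s}.
\]
In particular $|\psi(x_0)|\le C't^{-2s}$. We apply this with $t=|z(x_0)|$. For $t\ge2D$ we take $\psi=u-\sgn z(x_0)$ and $\psi=\partial_iu$. For $t\ge4D$ we take $\psi=\partial_{ij}u$, whose equation has the right-hand side $-W'''(u)\partial_iu\,\partial_ju=O(t^{-4s})$.
\end{proof}

\subsection{Weights}

Our large parameter is a length $\lambda\ge2$. We write $o(1)$ for quantities that tend to $0$ as $\lambda\to\infty$, with $s$ fixed, uniformly in $x$. Set
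\[
\ell(r)=\begin{cases}1&\text{if }s>1/2,\\ \int_1^rt^{-2s}dt&\text{if }s\le1/2,\end{cases}
\qquad\qquad\omega=(1-2s)_++o(1),
\]
and
\[
\langle x\rangle=(\lambda^2+|x|^2)^{1/2},\qquad m_\lambda(x)=\lambda^{7/2}\langle x\rangle^{-9/2}\ell(\langle x\rangle).
\]
Note that $m_\lambda=o(1)$. Since $r^{1-2s}/\ell(r)\to(1-2s)_+$ as $r\to\infty$, we have
\begin{equation}\label{omega}
\lambda^{7/2}\langle x\rangle^{-7/2-2s}\le C\omega\,m_\lambda(x).
\end{equation}
The quantity $\omega$ is small when $\lambda$ is large and $s$ is not much below $1/2$. This is the only source of the restriction $s>s_0$.

In $\R^8$, both $f=m_\lambda$ and $f=\langle x\rangle^{-6}$ satisfy
\begin{equation}\label{weight}
|\Ls f|\le C\langle x\rangle^{-2s}f .
\end{equation}
To see this, use Taylor's formula for increments $|w|\le\langle x\rangle/2$. For the other increments, use $\int_{B_{4\langle x\rangle}}f\le C\langle x\rangle^8f(x)$, which holds because the decay rates are less than $8$.

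Finally, we fix $\zeta\in C_c^\infty(B_5)$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_4$. By \eqref{omega},
\begin{equation}\label{cut}
|\Ls[\zeta(x/\lambda)]|\le C\lambda^8\langle x\rangle^{-8-2s}\le C\omega\,m_\lambda .
\end{equation}

\section{Idea of the proof: a reduction with inequalities}\label{idea}

The usual approximate solution is $v$ composed with the distance from a hypersurface. Inside the layer, its error is led by the mean curvature. A hypersurface close to $\Sigma$ with negative mean curvature should therefore give a subsolution. The difficulty is that this curvature is tiny. In Lemma \ref{geom} it is of order $|x|^{-9/2}$, whereas the error that $v(z)$ makes on the cone itself is of order $|x|^{-2s}$. To remove that error one would need a long chain of corrections, all with algebraic tails.

We avoid these corrections by moving the exact solution $U$ from the Fermi coordinates of $\Sigma$ to those of the perturbed hypersurface. The resulting error is proportional to the perturbation. To find its sign, the qualitative information \eqref{asym} is then enough.

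\subsection{The bifurcation inequality}

Let $\Psi_\lambda(x)=\lambda\Psi(x/\lambda)$. We define an inner and an outer approximate solution, each with a normal coordinate and a domain:
\[
\begin{array}{lll}
P^1_\lambda=v(z^1_\lambda),\quad&z^1_\lambda(x)=\lambda\tilde d(x/\lambda),\quad&\Omega^1_\lambda=\{|x|\le5K\lambda\},\\[1mm]
P^2_\lambda=U\circ\Psi_\lambda^{-1},&z^2_\lambda=z\circ\Psi_\lambda^{-1},&\Omega^2_\lambda=\{|x|\ge4\lambda\}.
\end{array}
\]
The next statement takes the place of the bifurcation equation.

\begin{proposition}\label{error}
There is a constant $c_*>0$ such that, for $\lambda$ large and $i=1,2$,
\[
F(P^i_\lambda)\le\big(C\omega-c_*1_{\{|z^i_\lambda|\le D\}}\big)\,m_\lambda\qquad\text{in }\Omega^i_\lambda .
\]
\end{proposition}

By our convention, $c_*$ and $C$ do not depend on $s$ when $s\le1/2$, although $D$ does. The proof is given in Section \ref{approx}.

\subsection{The auxiliary inequality: a gluing procedure}

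Outside the layer the error has no sign, but the potential is convex there. It is then enough to subtract a small multiple of $m_\lambda$. We set
\[
\eta=\frac{c_*}{2\alpha_1},\qquad\zeta^1_\lambda(x)=1-\zeta\Big(\frac x{K\lambda}\Big),\qquad\zeta^2_\lambda(x)=\zeta\Big(\frac x\lambda\Big),
\]
and we define the barriers
\begin{equation}\label{barrier}
\uu^i_\lambda=P^i_\lambda-\eta\,m_\lambda-3\zeta^i_\lambda,\qquad\uu_\lambda=\max\{\uu^1_\lambda,\uu^2_\lambda\}.
\end{equation}
By Lemma \ref{geom}(d), each of the two barriers controls the region where the other one is cut off. Sliding $\lambda$ down from infinity, we shall obtain the following estimate.

\begin{proposition}\label{trap}
There is $s_0\in(1/3,1/2)$ such that, for $s\in(s_0,1)$, there is $C_*=C_*(s,W)$ with the following property. Let $u:\R^8\to[-1,1]$ be continuous. Suppose that, in the open set $\{u<U\}$, it is locally of class $C^\beta$ with $\beta>2s$ and satisfies $F(u)\ge0$. Suppose also that $u\ge U-M(1+|x|)^{-6}$ for some $M$. Then
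\[
u\ge U-C_*(1+|x|)^{-5/2}\qquad\text{in }\R^8 .
\]
\end{proposition}

The point is that $C_*$ does not depend on $M$. We prove Proposition \ref{trap} in Section \ref{aux}, and we deduce the main results from it in Section \ref{final}.

\section{The approximate solutions}\label{approx}

\subsection{Projection}

We first show that an admissible perturbation of the kernel acts on a layer through its curvature $H$.

\begin{lemma}\label{proj}
Let $\Theta$ be admissible on $B_\rho\subset\R^N$, with curvature $H\le-c\mu$ and with $\rho\ge c\lambda$. Let $V(w)=v(z+w_N)$. If $N=2$, we also allow $V(w)=U(p+w)$ with $p=(40\rho,z)$. Then, for $\lambda$ large,
\[
I:=c_N\,\PV\int_{B_\rho}\frac{V(0)-V(w)}{|w|^{N+2s}}\,\Theta(w)\,dw\le\big(C\omega-c\,1_{\{|z|\le D\}}\big)\,\mu\,\ell(\rho).
\]
\end{lemma}

\begin{proof}
Let $\bar z=1+|z|$ and $R_0=\min\{4\bar z,\rho\}$. We write $I=I_1+I_2$, where $I_1$ is the integral over $B_{R_0}$.

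\emph{Step (i): small increments.} We remove the principal value by writing $I_1/c_N$ as the integral over $B_{R_0}$ of
\begin{equation}\label{sym}
\frac{\big(V(0)-V(w)+L(w)\big)\Theta(w)-\frac12L(w)\big(\Theta(w)-\Theta(-w)\big)}{|w|^{N+2s}},
\end{equation}
where $L(w)=\nabla V(0)\cdot w\,1_{\{|w|\le1\}}$. If $|z|\le8D$, then \eqref{adm} and the $C^2$ bound on $V$ give $|I_1|\le C_s\mu$.

If $|z|>8D$, then $V-\sgn z$ and its first two derivatives are $O(|z|^{-2s})$ in $B_{|z|/2}$, by Lemma \ref{tails}. As $|\Theta|\le C\mu|z|$ in $B_{R_0}$, that ball contributes at most $C\mu|z|^{1-2s}$. For $|w|\ge|z|/2$ we use only $|V|\le1$, and we get the same bound. Hence
\begin{equation}\label{I1}
|I_1|\le C\mu\bar z^{1-2s}+C_s\mu\,1_{\{|z|\le8D\}}.
\end{equation}

\emph{Step (ii): an identity.} Let $t\ne0$ and $\beta>N$. Integration by parts shows that, for $i,j<N$,
\[
\int_{\{w_N=t\}}w_iw_j|w|^{-\beta-2}dw'=\frac{\delta_{ij}}\beta\int_{\{w_N=t\}}|w|^{-\beta}dw'.
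\]
Consequently, the mean of $\Lambda$ on $\{w_N=t\}$ with respect to the weight $|w|^{-\beta}$ is
\begin{equation}\label{mean}
-\frac H2\,t+\Big(\frac{N+2s}\beta-1\Big)\Big(z+\frac t2\Big)\tr A .
\end{equation}

\emph{Step (iii): the case $s>1/2$.} Here $|I_2|\le C\mu\int_{4\bar z}^\infty t^{-2s}dt$, so $|I|\le C\mu\bar z^{1-2s}$. This is an arbitrarily small multiple of $\mu$ when $|z|$ is large. It is therefore enough to prove that, uniformly for $z$ in bounded sets,
\begin{equation}\label{limit}
I=\frac H2\,\mathfrak a(z)+o(1)\mu,\qquad\mathfrak a(z):=c_1\int_\R\frac{(v(z+t)-v(z))\,t}{|t|^{1+2s}}\,dt .
\end{equation}
Indeed, $\mathfrak a$ is continuous and positive.

Take a sequence $\lambda\to\infty$ along which $z$, $A/\mu$ and $g/\mu$ converge. By \eqref{asym} and the $C^3$ bound, $V-v(z+w_N)\to0$ in $C^2_{loc}$. By \eqref{adm}, $(\Theta-\Lambda)/\mu\to0$ pointwise. On all of $B_\rho$, the function \eqref{sym} is bounded by a multiple of $\mu\min\{|w|^2,|w|\}\,|w|^{-N-2s}$, and this is integrable because $s>1/2$. By dominated convergence we may replace $V$ by $v(z+w_N)$, $\Theta$ by $\Lambda$, and $B_\rho$ by $\R^N$, at the cost of $o(1)\mu$.

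The terms containing $L$ add up to an odd function, so they integrate to zero over $\{|w_N|>\epsilon\}$. We integrate the remaining term first in $w'$, using \eqref{mean} with $\beta=N+2s$ and
\[
c_N\int_{\{w_N=t\}}|w|^{-N-2s}dw'=c_1|t|^{-1-2s}.
\]
Letting $\epsilon\to0$, we obtain \eqref{limit}.

\emph{Step (iv): the case $s\le1/2$.} We estimate $I_2$, and we may assume that $R_0=4\bar z$. Let $\Lambda_0$ be the function $\Lambda$ with $z=0$. It is odd and homogeneous of degree one, and
\[
|\Theta-\Lambda_0|\le C\mu\big(|z|+|w|^2/\rho\big)\qquad\text{for }R_0\le|w|\le\rho .
\]
So we can replace $\Theta$ by $\Lambda_0$, with an error $O(\mu\rho^{1-2s})$. The term containing $V(0)$ then vanishes by oddness.

By Lemma \ref{tails}, $|V(w)-\sgn w_N|\le C|w_N|^{-1/2}$ when $|w_N|\ge2|z|+8D$. Hence the mean of $|V-\sgn w_N|$ on the sphere $\{|w|=t\}$ is at most $C(|z|+D)/t+Ct^{-1/2}$. Since $s\ge1/3$, we can replace $V(w)$ by $\sgn w_N$, with an error at most
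\[
C\mu\int_{4\bar z}^\rho t^{-2s}\Big(\frac{|z|+D}t+t^{-1/2}\Big)dt\le C\mu\rho^{1-2s}+C_s\mu .
\]
What is left of $I_2$ is
\[
-2c_N\int_{S^{N-1}\cap\{w_N>0\}}\Lambda_0\ \cdot\int_{R_0}^\rho t^{-2s}dt .
\]
By central projection, the first integral equals $\int_{\{w_N=1\}}\Lambda_0|w|^{-N-1}dw'$. By \eqref{mean} with $z=0$ and $\beta=N+1$, this is a positive dimensional constant times $-H/2+O((1-2s)\mu)$.

Together with \eqref{I1}, we have shown that, for all $|z|\le\rho$,
\[
I\le-c\mu\int_{R_0}^\rho t^{-2s}dt+C\mu\big((1-2s)\ell(\rho)+\rho^{1-2s}\big)+C_s\mu .
\]
Since $\ell(\rho)\to\infty$, the last two terms are at most $C\omega\mu\ell(\rho)$. The first term is never positive, and for $|z|\le D$ the integral in it is at least $\ell(\rho)-C_s$. This proves the lemma.
\end{proof}

\subsection{The proof of Proposition \ref{error}}

\emph{The inner solution.} Let $x\in\Omega^1_\lambda$, and put $\mu=1/\lambda$, $\rho=\rho_1\lambda$ and $z=z^1_\lambda(x)$. Then $m_\lambda(x)$ is comparable to $\mu\ell(\rho)$, and $\lambda^{-2s}\le C\omega m_\lambda(x)$.

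Suppose that $|z|>\rho$. By Lemma \ref{tails}, $P^1_\lambda-\sgn z$ and its first two derivatives are $O(\lambda^{-2s})$ in $B_{\rho/2}(x)$. Hence $F(P^1_\lambda)(x)=O(\lambda^{-2s})$, which is enough since $|z|>D$.

Suppose that $|z|\le\rho$. Write $\lambda S$ as a graph over its tangent plane at the point closest to $x$. Let $\Phi$ be the corresponding map of Lemma \ref{fermi}, with $N=8$. Then $\Phi(0)=x$ and $P^1_\lambda(\Phi(w))=v(z+w_8)=:V(w)$. Since $V$ solves \eqref{eq},
\[
F(P^1_\lambda)(x)=\Ls P^1_\lambda(x)-\Ls V(0)=c_8\,\PV\int_{B_\rho}\frac{V(0)-V(w)}{|w|^{8+2s}}\,\Theta_0(w)\,dw+O(\lambda^{-2s}).
\]
By Lemma \ref{geom}(c) and compactness, the curvature of $\Theta_0$ is at most $-c\mu$. The claim follows from Lemma \ref{proj}.

\medskip
\emph{The outer solution.} Let $x\in\Omega^2_\lambda$ and $p=\Psi_\lambda^{-1}(x)$. Put $r=|p|\ge3.9\lambda$ and $\mu=\lambda^{7/2}r^{-9/2}$. Then $m_\lambda(x)$ is comparable to $\mu\ell(r)$, and $\mu r^{1-2s}\le C\omega m_\lambda(x)$ by \eqref{omega}. The displacement $Y=\Psi_\lambda-\mathrm{id}$ satisfies
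\begin{equation}\label{Y}
|D^jY(q)|\le C\lambda^{7/2}|q|^{-5/2-j},
\end{equation}
which is $O(\mu r^{2-j})$ when $|q|$ is comparable to $r$. Since $U$ solves \eqref{eq}, a change of variables gives
\begin{equation}\label{comm}
F(P^2_\lambda)(x)=c_8\,\PV\int_{\R^8}\frac{U(p)-U(q)}{|p-q|^{8+2s}}\,\Xi(q)\,dq,
\end{equation}
where
\[
\Xi(q)=\Big(\frac{|p-q|}{|\Psi_\lambda(p)-\Psi_\lambda(q)|}\Big)^{8+2s}J\Psi_\lambda(q)-1 .
\]

\emph{Step (i): distant points.} If $|q-p|\ge cr$, then $|q|\le C|q-p|$. So \eqref{Y} gives
\[
|\Xi(q)|\le C\frac{|Y(p)|+|Y(q)|}{|p-q|}+C|DY(q)|\le C\mu r+C(\lambda/|q|)^{7/2}.
\]
Since $7/2<8$, any set of such points $q$ contributes $O(\mu r^{1-2s})$ to \eqref{comm}.

\emph{Step (ii): $p$ is far from the cone.} Let $(y,z)$ be the coordinates of $p$, and suppose that $|z|>y/40$. For $|w|\le r/100$ we have
\[
|\Xi(p+w)|\le C\mu r,\qquad|\Xi(p+w)-\Xi(p-w)|\le C\mu|w| .
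\]
By Lemma \ref{tails}, $U-\sgn z$ and its first two derivatives are $O(r^{-2s})$ in $B_{r/100}(p)$. Using \eqref{sym} and Step (i), we get $F(P^2_\lambda)(x)=O(\mu r^{1-2s})$. This is enough since $|z|>D$.

\emph{Step (iii): $p$ is near the cone.} Suppose that $|z|\le\rho:=y/40$. We now work in the $(y,z)$-plane. Since $y\ge3\lambda$, the disc $B_\rho(p)$ lies in the region where $\Psi_\lambda$ is the Fermi map of the curve $\lambda\Gamma(\cdot/\lambda)$. The points of $\R^8$ whose orbits lie outside this disc are covered by Step (i). By Lemma \ref{kernel}, the remaining part of \eqref{comm} is
\[
\PV\int_{B_\rho(p)}(U(p)-U(q))\big[k(\Psi_\lambda(p),\Psi_\lambda(q))J\Psi_\lambda(q)-k(p,q)\big]dq,
\]
where the Jacobian is now the two-dimensional one. With $q=p+w$, we write the bracket as $c_2\Theta(w)|w|^{-2-2s}$. Lemma \ref{kernel} gives
\[
\Theta(w)=\big(1+O(|w|/\rho)\big)\Big[(1+\Theta_0(w))\,e^{f(p+w)-f(p)}\big(1+O(\mu|w|^2/\rho)\big)-1\Big].
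\]
Here $\Theta_0$ is the function of Lemma \ref{fermi} for $N=2$, and $f=\varpi\circ\Psi_\lambda-\varpi$. The factor $1+O(\mu|w|^2/\rho)$ is the quotient of the two values of $G$. Indeed, the arguments of $G$ are $O(|w|^2/\rho^2)$, and $\Psi_\lambda$ changes them by a relative amount $O(\mu\rho)$.

By \eqref{Y}, $|\nabla f|\le C\mu$ and $|D^2f|\le C\mu/\rho$ in the disc. Therefore
\[
f(p+w)-f(p)=g\cdot w+O\big(\mu|w|(|z|+|w|)/\rho\big),\qquad g:=\nabla f(y,0).
\]
It follows that $\Theta$ is admissible, with this $g$ and with $A=\lambda^{-1}\kappa(y/\lambda)$. Since $\partial_z\varpi(y,0)=0$, we have $g_2=\lambda^{-1}(\nu\cdot\nabla\varpi(\Gamma))(y/\lambda)$. Hence the curvature of $\Theta$ is
\[
H=A-2g_2=\lambda^{-1}H_\Gamma(y/\lambda)\le-c\mu,
\]
by Lemma \ref{geom}(b). Lemma \ref{proj} concludes the proof.\qed

\section{Solving the auxiliary inequality}\label{aux}

In this section we assume that $\omega$ is smaller than a suitable constant $c$. For $s\le1/2$ this constant depends only on $W$. So the assumption holds for $s\in(s_0,1)$ and $\lambda\ge\lambda_0(s,W)$, with a suitable $s_0=s_0(W)<1/2$. We enlarge $\lambda_0$ finitely many times below.

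\subsection{Properties of the barriers}

\begin{lemma}\label{order}
For $\lambda\ge\lambda_0$ we have $\uu_\lambda\le U-\frac\eta2m_\lambda$ in $\R^8$, and $\uu_\lambda<-1$ in $B_{c\lambda}$.
\end{lemma}

\begin{proof}
By Lemma \ref{geom}(a) and the monotonicity of $U$, we have $U\circ\Psi_\lambda\ge U$, that is, $P^2_\lambda\le U$. Also $\uu^2_\lambda\le-2$ in $B_{4\lambda}$. This settles the outer barrier.

Outside $\Omega^1_\lambda$ we have $\uu^1_\lambda\le-2-\eta m_\lambda$. Since $\{d\ge0\}\subset\Sigma^+$, there is $\rho_2>0$ such that
\[
\{d\ge-\rho_2\}\cap\overline{B_{5K}}\subset\{z\ge\rho_2\}.
\]
Let $x\in\Omega^1_\lambda$. If $d(x/\lambda)\ge-\rho_2$, then $U(x)\ge1-C\lambda^{-2s}$ by Lemma \ref{tails}. Otherwise $P^1_\lambda(x)\le-1+C\lambda^{-2s}$, and this second case includes all $x\in B_{\rho_2\lambda}$. Both claims follow, because $C\lambda^{-2s}\le C\omega m_\lambda\le\frac\eta2m_\lambda$ in $\Omega^1_\lambda$.
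\end{proof}

\begin{lemma}\label{touch}
Let $u$ be as in Proposition \ref{trap} and let $\lambda\ge\lambda_0$. If $u\ge\uu_\lambda$ in $\R^8$, then $u>\uu_\lambda$ in $\R^8$.
\end{lemma}

\begin{proof}
Suppose that $u(x_0)=\uu^i_\lambda(x_0)$ for some $x_0$ and some $i$. Since $u\ge-1$, we have $\zeta^i_\lambda(x_0)<1$, so $x_0\in\Omega^i_\lambda$. By Lemma \ref{order}, $u(x_0)<U(x_0)$, and therefore $F(u)(x_0)\ge0$.

Write $P=P^i_\lambda(x_0)$ and $m=m_\lambda(x_0)$. The function $u-\uu^i_\lambda$ has a global minimum at $x_0$, so $\Ls u(x_0)\le\Ls\uu^i_\lambda(x_0)$. Using \eqref{weight}, \eqref{cut} and Proposition \ref{error}, we obtain
\begin{equation}\label{key}
0\le\big(C\omega-c_*1_{\{|z^i_\lambda(x_0)|\le D\}}\big)m+W'(u(x_0))-W'(P).
\end{equation}
Moreover,
\[
-1\le u(x_0)=P-\eta m-3\zeta^i_\lambda(x_0)<P\le1 .
\]
If $u(x_0)$ and $P$ both lie in $I_+$, or both lie in $I_-$, then \eqref{key} gives $0\le(C\omega-\alpha_0\eta)m$. This is false for small $\omega$. We call this the \emph{convex case}.

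\emph{Case (i): $\zeta^i_\lambda(x_0)=0$.} If $|z^i_\lambda(x_0)|>D$, then $|P|\ge1-\delta_0/2$. As $\eta m=o(1)$, we are in the convex case. If $|z^i_\lambda(x_0)|\le D$, then \eqref{key} gives
\[
0\le(C\omega-c_*+\alpha_1\eta)m=(C\omega-c_*/2)m,
\]
which is again false.

\emph{Case (ii): $\zeta^i_\lambda(x_0)>0$.} If $z^i_\lambda(x_0)\le-D$, then $P\in I_-$ and we are in the convex case. Otherwise $x_0/\lambda$ is at distance $o(1)$ from the compact set $X_i$, where
\[
X_1=\{\varphi\ge\varphi_0\}\cap\{4K\le|x|\le5K\},\qquad X_2=\Psi(\overline{\Sigma^+})\cap\{4\le|x|\le5\}.
\]
Let $j\in\{1,2\}$ be the other index. By Lemma \ref{geom}(d) and $K\ge2$, we have $z^j_\lambda(x_0)\ge c\lambda$ and $\zeta^j_\lambda(x_0)=0$. Hence $u(x_0)\ge\uu^j_\lambda(x_0)=1-o(1)$. So $u(x_0)$ and $P$ lie in $I_+$, and we are in the convex case once more.
\end{proof}

\subsection{The proof of Proposition \ref{trap}}

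For $|x|\ge c\lambda$ we have $m_\lambda(x)\ge c|x|^{-9/2}$. By Lemma \ref{order} and the lower bound on $u$, there is thus a radius $R_M$, independent of $\lambda\ge\lambda_0$, such that
\[
u>\uu_\lambda\qquad\text{in }B_{c\lambda}\cup\{|x|\ge R_M\}.
\]
In particular, $u>\uu_\lambda$ in $\R^8$ when $\lambda$ is large.

Consider the set of $\lambda\in[\lambda_0,\infty)$ for which $u>\uu_\lambda$ in $\R^8$. It is relatively open, because only the compact set $\overline{B_{R_M}}$ matters. It is closed by Lemma \ref{touch}. So it contains $\lambda_0$, and
\[
u\ge\uu^2_{\lambda_0}=U\circ\Psi_{\lambda_0}^{-1}-\eta\,m_{\lambda_0}-3\zeta^2_{\lambda_0}.
\]
Since $U$ is Lipschitz, Lemma \ref{geom}(a) shows that the right-hand side is at least $U-C_*(1+|x|)^{-5/2}$. Here $C_*$ depends only on $s$ and $W$.\qed

\section{Proof of the main results}\label{final}

Throughout this section $s\in(s_0,1)$ is fixed.

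\subsection{Minimizers: the proof of Theorem \ref{main}(i) and of Corollary \ref{cor}}

Let $u_R$ minimize $\mathcal E(\cdot\,;B_R)$ among the functions equal to $U$ outside $B_R\subset\R^8$. It exists by the direct method, and we may assume that $|u_R|\le1$ by truncation. It solves \eqref{eq} in $B_R$ and is smooth there.

The function $u_R-U$ vanishes outside $B_R$, and its fractional Laplacian is bounded in $B_R$. Such functions belong to $C^s(\R^8)$, by \cite{RS}. Proposition \ref{trap} therefore applies to $u_R$, and also to $-u_R(x^*)$. We get
\begin{equation}\label{close}
|u_R-U|\le C_*(1+|x|)^{-5/2}.
\end{equation}
By interior estimates, a subsequence of $u_R$ converges in $C^2_{loc}$ to an entire solution $u$ as $R\to\infty$. Inequalities \eqref{min} and \eqref{close} pass to the limit.

By \eqref{close} and \eqref{asym}, $u(t\xi)\to\pm1$ as $t\to+\infty$, for $\xi\in\Sigma^\pm$. Both $\Sigma^+$ and $\Sigma^-$ are open and symmetric about the origin, so both meet every half-space $\{e\cdot\xi>0\}$. Hence $u$ is not of the form $f(e\cdot x)$.

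For $n>8$, we regard $u$ as a function on $\R^n$. By Plancherel's identity, $\int\psi\Ls\psi$ is at least the integral of the same quantity over the slices parallel to $\R^8$. So \eqref{min} holds in $\R^n$. This proves Theorem \ref{main}(i).

\medskip
To prove Corollary \ref{cor}, take the quartic potential and $s\in(s_0,1/2)$. The functions $u^\epsilon=u(\cdot/\epsilon)$ converge almost everywhere to $\sgn z$. They are minimizers for the potential $\epsilon^{-2s}W$.

Let $B$ be a ball, and let $E$ be a set which coincides with $\Sigma^+$ outside $B$ and has $\Per_{2s}(E;B)<\infty$. Let $\tilde u^\epsilon$ be equal to $1_E-1_{E^c}$ in $B$ and to $u^\epsilon$ outside $B$. Since $s<1/2$, the kernel is integrable on $B\times B^c$. So $\tilde u^\epsilon-u^\epsilon$ is a bounded function in $H^s$ with compact support, and by mollification it may be used in \eqref{min}. As $W(\tilde u^\epsilon)=0$ in $B$, we get
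\[
\iint_{Q(B)}\frac{|u^\epsilon(x)-u^\epsilon(\tilde x)|^2}{|x-\tilde x|^{8+2s}}\le\iint_{Q(B)}\frac{|\tilde u^\epsilon(x)-\tilde u^\epsilon(\tilde x)|^2}{|x-\tilde x|^{8+2s}} .
\]
We let $\epsilon\to0$, using Fatou's lemma on the left and dominated convergence on the right. This gives $\Per_{2s}(\Sigma^+;B)\le\Per_{2s}(E;B)$, so the corollary holds with $\sigma_0=2s_0$.\qed

\subsection{A family of monotone solutions}

We write the points of $\R^9$ as $(x,t)$, with $x\in\R^8$. For $\theta\in[0,1]$, set
\[
g_\theta(x,t)=v((1-\theta)t)+\theta\big(1-|v((1-\theta)t)|\big)U(x).
\]
Then $g_0=v(t)$ and $g_1=U(x)$. The functions $g_\theta$ are uniformly Lipschitz and invariant in $x$, and they satisfy $|g_\theta|\le1$ and $g_\theta(x^*,-t)=-g_\theta(x,t)$. For $\theta<1$, $g_\theta$ is strictly increasing in $t$ and tends to $\pm1$ as $t\to\pm\infty$.

For $R\ge1$, let
\[
\chi_R(x)=(\alpha_1+1)\min\{1,(|x|-R)_+\}.
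\]
We consider solutions with values in $[-1,1]$ of
\begin{equation}\label{pen}
F(u)+\chi_R(x)(u-g_\theta)=0\qquad\text{in }\R^9 .
\end{equation}
By the resolvent estimate, they are bounded in $C^\beta(\R^9)$ for some $\beta>2s$, uniformly in $\theta$ and $R$. So we can pass to locally uniform limits in the equation. The difference of two solutions satisfies a linear equation whose potential is at least $1$ where $|x|\ge R+1$.

\begin{lemma}\label{family}
For $\theta\in[0,1)$, equation \eqref{pen} has exactly one solution $u_\theta$ which is nondecreasing in $t$. It is invariant in $x$ and satisfies $u_\theta(x^*,-t)=-u_\theta(x,t)$. It depends continuously on $\theta$ for locally uniform convergence, and $u_0=v(t)$.
\end{lemma}

\begin{proof}
\emph{Step (i): existence.} Let $\alpha=2\alpha_1+1$. The map
\[
u\mapsto(\alpha+\Ls)^{-1}\big(\alpha u-W'(u)-\chi_R(u-g_\theta)\big)
\]
sends the functions with values in $[-1,1]$ into themselves and preserves their order. It also preserves monotonicity in $t$. Its iterates, starting from $-1$, increase to a solution which is nondecreasing in $t$.

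\emph{Step (ii): limits.} Let $u$ be any solution which is nondecreasing in $t$. Its limit $u^+$ as $t\to+\infty$ solves $F(u^+)+\chi_R(u^+-1)=0$ in $\R^8$. By (M1), $u^+>-1$. For $T\in\R$, the function $\psi_T=u^+-v(x_1-T)$ satisfies
\[
\Ls\psi_T+V\psi_T=\chi_R\,(1-v(x_1-T)),
\]
where $V$ is bounded and $V\ge1$ outside $B_{R+1}$. The right-hand side is nonnegative and not identically zero.

If $\psi_T\ge0$ in $\overline{B_{R+1}}$, then $\psi_T\ge0$ in $\R^8$ by (M2), and so $\psi_T>0$ by (M1). This hypothesis holds for $T$ large. By continuity it then holds for all $T$. Letting $T\to-\infty$, we get $u^+\equiv1$. In the same way $u\to-1$ as $t\to-\infty$. Both limits are locally uniform in $x$, and $|u|<1$ by (M1).

\emph{Step (iii): uniqueness.} Let $u$ and $\tilde u$ be two such solutions. Choose $L$ so that, for $|x|\le R+1$, both take values in $I_\pm$ when $\pm t\ge L$. Let $X=\overline{B_{R+1}}\times[-L,L]$. For $T\ge0$, the function $\psi_T(x,t)=\tilde u(x,t+T)-u(x,t)$ satisfies
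\[
\Ls\psi_T+V\psi_T=\chi_R\,\big(g_\theta(x,t+T)-g_\theta(x,t)\big)\ge0,
\]
with $V$ bounded. Consider a point outside $X$ where $\psi_T<0$. Either $|x|\ge R+1$, or the values $\tilde u(x,t+T)$ and $u(x,t)$ lie in the same interval $I_\pm$. In both cases $V\ge\min\{1,\alpha_0\}$.

So, by (M2), $\psi_T\ge0$ in $X$ implies $\psi_T\ge0$ in $\R^9$. If in addition $T>0$, the right-hand side is not identically zero, and $\psi_T>0$ by (M1). Since $\max_Xu<1$, we have $\psi_T>0$ in $X$ for $T$ large. Decreasing $T$ to $0$, we find $\tilde u\ge u$. Exchanging the two solutions gives $\tilde u=u$.

The symmetries, the continuity in $\theta$ and the identity $u_0=v(t)$ follow from uniqueness and compactness.
\end{proof}

\subsection{The proof of Theorem \ref{main}(ii)}

By \eqref{asym}, we can fix a point $x_0\in\R^8$, independent of $R$, such that
\[
U(x_0)-C_*(1+|x_0|)^{-5/2}\ge3/4 .
\]
We measure the distance of a function $u$ from the flat layer by
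\[
\mathcal N(u)=\max\big\{|u(x_0,0)|,\ |u(0,1)-v(1)|\big\}.
\]

Fix $R$. We have $\mathcal N(u_0)=0$. Along a sequence $\theta\to1$, the functions $u_\theta$ converge to a solution $\bar u$ of \eqref{pen} with $\theta=1$, which is nondecreasing in $t$. Its limit $u^-$ as $t\to-\infty$ solves
\[
F(u^-)+\chi_R(u^--U)=0\qquad\text{in }\R^8 .
\]
Thus $F(u^-)\ge0$ wherever $u^-<U$.

The difference $u^--U$ solves a homogeneous linear equation whose potential is at least $1$ outside $B_{R+1}$. By \eqref{weight}, $\langle x\rangle^{-6}$ (with $\lambda=2$, say) is a supersolution of this equation outside a larger ball. So (M2) gives $|u^--U|\le M(1+|x|)^{-6}$, for some $M$ depending on $R$. Proposition \ref{trap} now yields
\[
\bar u(x_0,0)\ge u^-(x_0)\ge3/4 .
\]
By continuity in $\theta$, there is $\theta_R\in(0,1)$ such that $\mathcal N(u_{\theta_R})=v(1)/2$.

Now let $R\to\infty$. A subsequence of $u_{\theta_R}$ converges locally uniformly to a solution $u$ of \eqref{eq} in $\R^9$. This solution is invariant in $x$ and nondecreasing in $t$, and
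\[
u(x^*,-t)=-u(x,t),\qquad\mathcal N(u)=v(1)/2 .
\]
In particular, $u(0,0)=0$ and $u(0,1)\ge v(1)/2$. So $\partial_tu$ is not identically zero. It is a nonnegative solution of the linearized equation, hence $\partial_tu>0$ by (M1). It follows that $|u|<1$.

Suppose that $u$ is one-dimensional. By invariance, $\nabla u(0,0)$ is parallel to the $t$-axis, and it is not zero. Hence $u=f(t)$, with $f$ odd and increasing. The limit $f(+\infty)$ is a zero of $W'$ in $(0,1]$, so it equals $1$. By Proposition \ref{known}(i), $f=v$. Then $\mathcal N(u)=0$, a contradiction.

For $n>9$, we regard $u$ as a function of $(x_1,\dots,x_8,x_n)$.\qed

\end{document}
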